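\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\bbP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\calI}{\mathcal I}
\newcommand{\calK}{\mathcal K}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
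\newcommand{\sG}{\mathsf G}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\Mo}{M}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Characteristic cycles of moduli of bundles]{On the characteristic cycles of moduli spaces of bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 14H60, 32S60; Secondary 14L24, 14N35, 55N33.}
\keywords{Moduli of bundles, characteristic cycle, Euler obstruction, intersection cohomology, vanishing cycles.}

\begin{abstract}
We determine two local invariants of the moduli spaces of semistable vector bundles on a curve, in every rank and degree. The characteristic cycle of the intersection complex is shown to be irreducible, and MacPherson's Euler obstruction is given at every point by a closed formula. Both results come from a theorem on the quotient of an arbitrary orthogonal representation of a reductive group, which reduces vanishing cycles on the quotient to the orbit space of a compact group. As applications, we find the characteristic cycle of the moduli space of principal bundles for every semisimple group, prove Poincar\'e duality over the integers for the intersection cohomology of the moduli of vector bundles, and compute the Betti numbers of the spaces of irreducible tuples of Hermitian matrices.
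\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns two invariants of a singular complex variety $X$. One is the characteristic cycle $\CC(\IC_X)$ of the intersection complex. The other is the local Euler obstruction $\Eu_X$, the constructible function which corresponds to the Chern--Mather class in MacPherson's theory \cite{Mac}. Both depend on the limits of tangent spaces at the singular points, and neither is determined by the stalks of $\IC_X$.

Their computation is a standard problem of singularity theory, solved for rather few families. For Schubert varieties in Grassmannians the characteristic cycle is irreducible \cite{BFL}, while for Schubert varieties in the flag variety of $\GL_8$ it need not be \cite{KSa}. Further cases include Hermitian symmetric spaces \cite{BF}, determinantal varieties \cite{Ra, Z, GGR, LR}, and the Euler obstructions of toric varieties \cite{MT}.

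We solve the problem for the moduli space $M(r,d)$ of semistable vector bundles of rank $r$ and degree $d$ on a smooth connected projective complex curve $C$ of genus $g\geq 2$. Its local structure was studied by Laszlo \cite{La}. Its rational intersection cohomology was studied by Kirwan \cite{Ki2}, and is now known, together with the stalks of the intersection complex, through Donaldson--Thomas theory \cite{MR, MoR}. We know of no earlier computation of the two invariants above beyond the points where the transversal singularity is determinantal or toric.

\begin{thm}[Theorem \ref{thm:curves}]\label{intro:curves}
The following holds for all $r\geq1$, $d\in\Z$ and $g\geq 2$.
\begin{enumerate}
\item The characteristic cycle of $\IC_{M(r,d)}$ is irreducible.
\item Let $E=\bigoplus_iE_i^{\oplus m_i}$ be polystable, with the $E_i$ stable, pairwise non-isomorphic, and of ranks $r_i$. With $\mu$ the M\"obius function, the Euler obstruction of $M(r,d)$ at $E$ is
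\begin{equation}\label{eq:main}
\frac{1}{(g-1)r^2}\sum_{k\mid\gcd(m_i)}\mu(k)(-1)^{(g-1)(r-r/k)}
\prod_i\binom{\frac{(g-1)rr_i+m_i}{k}-1}{\frac{m_i}{k}}.
\end{equation}
\item The intersection complex with coefficients in $\Z$ is Verdier self-dual. In particular, the intersection pairing on $\IH^*(M(r,d);\Z)$ modulo torsion is unimodular.
\item Let $\sG$ be a connected semisimple group, and $M_\sG$ a component of the moduli space of semistable $\sG$-bundles on $C$. Then $\CC(\IC_{M_\sG})$ is the sum, with multiplicities one, of the conormal varieties of the Luna strata which consist of stable bundles.
\end{enumerate}
\end{thm}

The property of these spaces which matters is that their deformation spaces carry invariant quadratic forms. Let $M$ be the good moduli space of a smooth stack. For $x\in M$, let $G_x$ and $T_x$ be the stabilizer and the tangent space of the closed point over $x$. We call $M$ \emph{orthogonal} if every $T_x$ is an orthogonal representation of $G_x$ (Definition \ref{def:orth}). Such stacks are studied in \cite{BDIKP}. In this case $T_x$ is the complexification of a real representation $W_x$ of a maximal compact subgroup $K_x\subset G_x$. Write $W_x^\circ$ for the union of the principal orbits.

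\begin{thm}[Theorem \ref{thm:main}]\label{intro:main}
Let $M$ be an orthogonal moduli space, and $x\in M$.
\begin{enumerate}
\item $\Eu_M(x)$ is the Euler characteristic of the manifold $W_x^\circ/K_x$.
\item The stratum through $x$ has multiplicity $1$ in $\CC(\IC_M)$ if the image of $G_x$ in $\GL(T_x)$ is a finite subgroup of $\SL(T_x)$. Otherwise it has multiplicity $0$.
\item If all the groups $G_y$, $y\in M$, are connected, then $\CC(\IC_M)$ is irreducible, $\IC_M(\Z)$ is self-dual, and the local intersection cohomology at $x$ with coefficients in $\Z$ is $H^*(W_x^\circ/K_x;\Z)$.
\end{enumerate}
\end{thm}

The proof starts from the observation that the invariant quadratic form, seen as a linear function on the quotient, is generic in the sense of stratified Morse theory. Its vanishing cycles can be computed in two ways. On the quotient they reduce to the real orbit space, which has half the dimension (Theorem \ref{thm:reduction}). On the stack they are given by a Thom isomorphism, and they start in too high a degree to contain a contribution of $\IC_M$, unless the orbits are finite.

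The second computation is a case of a familiar device of cohomological Donaldson--Thomas theory, where quadratic terms of a potential, or variables in which it is linear, are eliminated from critical cohomology \cite{KS, D}. The comparison of intersection cohomology with equivariant cohomology is due to Kirwan \cite{Ki1} and Woolf \cite{W}. The version we need is proved in Appendix \ref{App}. The passage from characteristic cycles to integral coefficients follows Vilonen--Williamson \cite{VW}.

\section{The Morse groups of an orthogonal quotient}\label{sec:morse}

Varieties are complex and carry the classical topology. Sheaves have coefficients in a ring $R$, which is $\Z$ or a field.

\subsection{Morse groups via complex links}\label{subsec:links}
Let $X$ be an irreducible variety, embedded in a smooth one, with a Whitney stratification by connected strata. Write $X^\circ$ for the open stratum. A bounded complex is \emph{constructible} if its cohomology sheaves are locally constant on the strata and have finitely generated stalks. Let $\IC_X(R)$ be the intermediate extension of $R_{X^\circ}[\dim X]$, and put
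\[
\calI_X(R):=\IC_X(R)[-\dim X],\qquad \IH^*(X;R):=H^*(X,\calI_X(R)).
\]
When $R$ is omitted it is $\Q$.

Let $x$ lie in a stratum $S$, and let $(X',0)\subset(\C^N,0)$ be a normal slice at $x$. A linear form $\ell$ on $\C^N$ is \emph{degenerate} if it is a limit of linear forms $\ell_n$, where $\ell_n$ vanishes on the tangent space of a stratum of $X'$ at a point $x_n\neq0$, and $x_n\to0$. For nondegenerate $\ell$ and $0<\delta\ll\epsilon\ll1$, the \emph{complex link} is
\[
L_x:=X'\cap\{|z|\leq\epsilon\}\cap\ell^{-1}(\delta).
\]
The \emph{Morse complex} $\Mo_S(F)$ of a constructible complex $F$ is defined by the triangle
\[
\Mo_S(F)\to F_x\to R\Gamma(L_x,F)\to .
\]
Up to isomorphism it does not depend on the choices. We use the following standard facts. For (1) and (2) see \cite[Part II]{GM}, \cite[\S10.3]{KSc} and \cite[Chapters 5, 6]{Sch}. For (3) see \cite{BLS}.
\begin{enumerate}
\item If $F[\dim X]$ is perverse, then $\Mo_S(F)$ is concentrated in degree $\codim S$. It therefore defines an exact functor on constructible perverse sheaves. If $S$ is open in the support of $F$, then $\Mo_S(F)=F_x$.
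\item The characteristic cycle is $\CC(\IC_X)=\sum_Sc_S[\overline{T^*_S}]$, where $T_S^*$ is the conormal bundle of $S$, and
\[
c_S=\dim H^{\codim S}\Mo_S(\calI_X).
\]
\item The function $\Eu_X$ is constant on strata, equals $1$ on $X^\circ$, and satisfies
\begin{equation}\label{eq:BLS}
\Eu_X(x)=\int_{L_x}\Eu_X\,d\chi\qquad\text{for }x\notin X^\circ.
\end{equation}
\end{enumerate}
The integral is taken with respect to the compactly supported Euler characteristic. As $L_x$ meets only strata of larger dimension than $S$, the conditions in (3) determine $\Eu_X$. It follows that
\begin{equation}\label{eq:irred}
\text{if $\CC(\IC_X)$ is irreducible, then $\Eu_X(x)=\chi\big((\calI_X)_x\big)$ for all $x$.}
\end{equation}

\subsection{Orthogonal quotients and their real forms}\label{subsec:real}
Let $K$ be a compact Lie group with Lie algebra $\fk$, acting linearly and isometrically on a Euclidean space $(W,\langle\ ,\ \rangle)$. Let $G$ be the complexification of $K$, and $V=W\oplus iW$. The quadratic form
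\[
\kappa(a+ib)=|a|^2-|b|^2+2i\langle a,b\rangle
\]
is $G$-invariant. Every orthogonal representation of a reductive group arises in this way. Let $p:V\to X:=V\git G$ be the quotient map. We regard $\kappa$ also as a function on $X$.

The Kempf--Ness set of $V$ is
\[
\calK:=\{a+ib\mid \langle\xi a,b\rangle=0\text{ for all }\xi\in\fk\}.
\]
Each $v\in\calK$ has a closed $G$-orbit, the stabilizer $G_v$ is the complexification of $K_v$, and $p$ induces a homeomorphism $\calK/K\cong X$ (see \cite{S2}). As $W\subset\calK$, the real orbit space
\[
X_\R:=W/K
\]
is a closed subspace of $X$.

We stratify $X$ by the conjugacy class of the stabilizer of the closed orbit \cite{Lu}. For $v\in\calK$, the stratum through $p(v)$ is the image of a Zariski open neighborhood of $v$ in $V^{G_v}=W^{K_v}\otimes\C$. Hence every stratum is connected and meets $X_\R$.

Let $w\in W$ and $x=p(w)$. Decompose the slice representation of $K_w$ as
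\[
(\fk w)^\perp=W^{f}\oplus W',
\]
where $W^f$ is the fixed part. Let $V^f,V'$ be the complexifications. By Luna's slice theorem, $n\mapsto p(w+n)$ induces a stratified analytic isomorphism of germs
\begin{equation}\label{eq:slice}
(V^f\times V'\git G_w,\,0)\cong(X,x).
\end{equation}
By the slice theorem for compact groups, it restricts to a homeomorphism of germs $(W^f\times W'/K_w,0)\cong(X_\R,x)$. See \cite[\S5]{S1} for the comparison of the two settings. In particular, the stratification of $X$ is analytically locally trivial, hence Whitney.

The form $\kappa$ is a nonconstant invariant on $V'$ when $W'\neq0$. So $x\in X^\circ$ if and only if $W'=0$, that is, if and only if $Kw$ is a principal orbit. Thus $X^\circ\cap X_\R=W^\circ/K$, where $W^\circ$ is the union of the principal orbits.

\subsection{A real description of the Morse groups}
For $x=p(w)\notin X^\circ$ and small $\delta>0$, we use \eqref{eq:slice} to define the \emph{real link}
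\[
L_x^\R:=\{a\in W'\mid |a|^2=\delta\}/K_w\subset X_\R.
\]
For a stratum $S$, let $i_S:S\cap X_\R\to X_\R$ be the inclusion. The proof of the next theorem occupies \S\ref{sec:proof}.

\begin{theorem}\label{thm:reduction}
Let $F$ be a constructible complex on $X$, let $S\neq X^\circ$ be a stratum, and let $x\in S\cap X_\R$.
\begin{enumerate}
\item The complex link $L_x$ can be chosen to contain $L_x^\R$, in such a way that the restriction $R\Gamma(L_x,F)\to R\Gamma(L_x^\R,F)$ is an isomorphism.
\item There is an isomorphism $\Mo_S(F)\cong\big(i_S^!(F|_{X_\R})\big)_x$.
\item Assume $W^K=0$ and $S=\{0\}$. Put $X^+:=\{\re\kappa>0\}\subset X$. Then $\Mo_S(F)\cong R\Gamma(X,X^+;F)$.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{thm:reduction}}\label{sec:proof}

\subsection{Reduction to the real link}
Statements (1) and (2) are local. By \eqref{eq:slice}, we may therefore assume throughout that $W\neq0$, $W^K=0$ and $x=0$, provided that in proving (1) and (2) we use $F$ only near $0$.

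Choose homogeneous generators $f_1=\kappa,f_2,\dots,f_N$ of $\C[V]^G$ of positive degrees. As $W^K=0$, these degrees are at least $2$. The generators embed $X$ in $\C^N$, and $\kappa$ is the restriction of the coordinate $z_1$. We postpone the proof of the following lemma to \S\ref{subsec:generic}.

\begin{lemma}\label{lem:generic}
The linear form $z_1$ is nondegenerate at $0\in X$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
We identify $X$ with $\calK/K$. For $0<\delta<\epsilon^2\leq\infty$, put
\[
Y_{\epsilon,\delta}:=\{v\in\calK\mid \kappa(v)=\delta,\ |v|\leq\epsilon\}/K.
\]

\textbf{Step 1.} We claim that restriction is an isomorphism
\begin{equation}\label{eq:contract}
R\Gamma(Y_{\epsilon,\delta},F)\cong R\Gamma(L_0^\R,F).
\end{equation}
The equation $\kappa(a+ib)=\delta$ says that $a\perp b$ and $|a|^2=\delta+|b|^2$. Then $|v|^2=\delta+2|b|^2$. So $\rho:=|b|$ is a proper map from $Y_{\epsilon,\delta}$ to the interval $J=\{\rho\geq0\mid\delta+2\rho^2\leq\epsilon^2\}$, and $\rho^{-1}(0)=L_0^\R$.

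Let $Y_1$ be the quotient by $K$ of the set of orthonormal pairs $(\hat a,\hat b)$ in $W$ with $\hat b\perp\fk\hat a$. We have a homeomorphism
\[
Y_1\times(J\setminus0)\to Y_{\epsilon,\delta}\setminus L_0^\R,\qquad
(\hat a,\hat b,\rho)\mapsto\sqrt{\delta+\rho^2}\,\hat a+i\rho\,\hat b.
\]
The stabilizer in $K$ of the vector on the right is $K_{\hat a}\cap K_{\hat b}$, whatever the value of $\rho>0$. Hence each line $\{y\}\times(J\setminus0)$ lies in one stratum. Lemma \ref{lem:contraction} now gives \eqref{eq:contract}.

\textbf{Step 2.} By Lemma \ref{lem:generic}, the sets $L_{\epsilon,\delta}:=X\cap\{|z|\leq\epsilon\}\cap\kappa^{-1}(\delta)$, for $0<\delta\ll\epsilon\ll1$, are complex links at $0$. The conditions $|v|\leq\epsilon$ and the conditions $|z|\leq\epsilon$ both define fundamental systems of neighborhoods of $0$. We may thus choose small radii such that, for all sufficiently small $\delta$,
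\[
Y_{\epsilon_1,\delta}\supset L_{\epsilon_2,\delta}\supset Y_{\epsilon_3,\delta}\supset L_{\epsilon_4,\delta}.
\]
Restriction from the first space to the third is an isomorphism on the cohomology of $F$, by Step 1. So is restriction from the second to the fourth, since both compute the stalk of the nearby cycles. Therefore all three consecutive restrictions are isomorphisms. Together with \eqref{eq:contract}, this proves (1).

\textbf{Step 3.} Near $0$, the space $X_\R$ is the cone over $L_0^\R$, and each open ray lies in one stratum. Hence there is a triangle
\[
i_{\{0\}}^!(F|_{X_\R})\to F_0\to R\Gamma(L_0^\R,F)\to,
\]
whose second arrow is restriction from a small neighborhood of $0$. Comparing it with the definition of $\Mo_S(F)$, we get (2) from (1).

\textbf{Step 4.} Let $F$ be defined on all of $X$. Scalar multiplication preserves the strata. Lemma \ref{lem:contraction}, with $\rho=|v|$, gives $R\Gamma(X,F)=F_0$. The map $(v,z)\mapsto\sqrt z\,v$ is a stratified homeomorphism $\kappa^{-1}(\delta)\times\{\re z>0\}\cong X^+$. By \eqref{eq:contract} with $\epsilon=\infty$, restriction gives
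\[
R\Gamma(X^+,F)\cong R\Gamma(\kappa^{-1}(\delta),F)\cong R\Gamma(L_0^\R,F).
\]
So (3) follows from (1).
\end{proof}

\subsection{Proof of Lemma \ref{lem:generic}}\label{subsec:generic}
Suppose that $\ell_n\to z_1$, that $0\neq x_n\to0$, and that $\ell_n$ vanishes on the tangent space at $x_n$ of the stratum $S_n$ through $x_n$. Lift $x_n$ to $v_n\in\calK$. Then $v_n\neq0$, and $v_n\to0$ because $\calK/K\to X$ is a homeomorphism.

Put $h_n:=\ell_n\circ p$ and $H:=G_{v_n}$. A neighborhood of $v_n$ in $V^H$ is mapped by $p$ into $S_n$. Hence the linear form $dh_n(v_n)$ vanishes on $V^H$. This form is $H$-invariant and $H$ is reductive, so $dh_n(v_n)=0$ on all of $V$.

On the other hand, $h_n=\kappa+\sum_it_{n,i}f_i$ with $t_{n,i}\to0$. We have $|d\kappa(v)|=2|v|$. As $\deg f_i\geq2$, there is a constant $c$ with $|df_i(v)|\leq c|v|$ for $|v|\leq1$. For large $n$ we get
\[
0=|dh_n(v_n)|\geq\Big(2-c\sum_i|t_{n,i}|\Big)|v_n|>0,
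\]
a contradiction. \qed

\section{The Donaldson--Thomas invariants of a symmetric quiver}\label{sec:quiver}

Here we collect what is needed about the intersection cohomology of the local models of $M(r,d)$. This section is independent of the previous two.

\subsection{Symmetric quivers}\label{subsec:symmetric}
Let $Q$ be a finite quiver with vertex set $I$ and with $a_{ij}=a_{ji}$ arrows from $i$ to $j$. Its Euler form is $(m,m')_Q=\sum_im_im_i'-\sum_{i,j}a_{ij}m_im'_j$. For $m\in\N^I$, put
\[
V_m:=\bigoplus_{i,j}\Hom(\C^{m_i},\C^{m_j})^{\oplus a_{ij}},\qquad
G_m:=\prod_i\GL_{m_i},\qquad X_m:=V_m\git G_m.
\]
The representation $V_m$ is orthogonal. To get a real form, pair each arrow between distinct vertices with an opposite arrow, require paired maps to be adjoint, and require loops to be Hermitian.

Let $b_{m,k}:=\dim\IH^{2k}(X_m)$ if $Q$ has a simple representation of dimension $m$, and $b_{m,k}:=0$ otherwise. The odd intersection cohomology of $X_m$ vanishes; this follows, for instance, from Lemma \ref{lem:summand} with $U=\emptyset$. Write $\epsilon_m:=(-1)^{(m,m)_Q}$.

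\begin{theorem}[Meinhardt--Reineke \cite{MR}; see also \cite{E}]\label{thm:MR}
The series
\[
A(x):=\sum_{m\in\N^I}\frac{(-q^{1/2})^{(m,m)_Q}}{\prod_i(1-q)\cdots(1-q^{m_i})}\,x^m
\]
has the product expansion
\[
A(x)=\prod_{m\neq0}\ \prod_{j,k\geq0}\big(1-q^{(m,m)_Q/2+j+k}x^m\big)^{-\epsilon_mb_{m,k}}.
\]
\end{theorem}

We call $e_m:=\sum_kb_{m,k}$ the numerical Donaldson--Thomas invariant. As $X_m$ is a cone, we have
\begin{equation}\label{eq:stalk}
\chi\big((\calI_{X_m})_0\big)=\chi\big(\IH^*(X_m)\big)=e_m
\end{equation}
whenever there is a simple representation of dimension $m$.

\subsection{The quivers attached to a curve}
Fix positive integers $h$ and $r_i$, $i\in I$, and take
\begin{equation}\label{eq:quiver}
a_{ij}=\delta_{ij}+hr_ir_j.
\end{equation}
Put $r(m):=\sum_ir_im_i$. Then $(m,m')_Q=-h\,r(m)r(m')$ and $\epsilon_m=(-1)^{hr(m)}$. Each vertex has at least two loops, and any two vertices are joined in both directions. By the criterion of Le Bruyn--Procesi \cite{LP}, every $m\neq0$ is the dimension vector of a simple representation.

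For one vertex, the next formula is due to Reineke \cite{Re1, Re2}. We follow his method of functional equations.

\begin{prop}\label{prop:formula}
For the quiver \eqref{eq:quiver} and $m\neq0$, put $B(m):=\prod_i\binom{hr_ir(m)+m_i-1}{m_i}$. Then
\[
e_m=\frac{1}{h\,r(m)^2}\sum_{k\mid m}\mu(k)\,\epsilon_m\epsilon_{m/k}\,B(m/k).
\]
\end{prop}

\begin{proof}
Let $A_i$ be the series $A$ with $x_i$ replaced by $qx_i$. By Theorem \ref{thm:MR}, the coefficients of $A/A_i$ are Laurent polynomials in $q^{1/2}$, and at $q^{1/2}=1$ this quotient becomes
\[
y_i:=\prod_{m\neq0}(1-x^m)^{-m_i\epsilon_me_m}.
\]
Likewise, for $c\in\Z^I$, the quotient $A\big((q^{c_j}x_j)_j\big)/A(x)$ becomes $\prod_jy_j^{-c_j}$.

The definition of $A$ gives
\[
A-A_i=(-q^{1/2})^{-hr_i^2}\,x_i\,A\big((q^{-hr_ir_j}x_j)_j\big).
\]
Divide by $A$ and set $q^{1/2}=1$. With $Y:=\prod_jy_j^{r_j}$ and $u_i:=(-1)^{hr_i}x_i$, we get $1-y_i^{-1}=u_iY^{hr_i}$. Therefore
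\[
Y=\prod_i(1-u_iY^{hr_i})^{-r_i}.
\]
Replace $u_i$ by $u_is^{r_i}$, and put $z:=sY^h$. Then $z=s\Psi(z)$, where $\Psi(z)=\prod_i(1-u_iz^{r_i})^{-hr_i}$. By Lagrange inversion, $[s^n]\log(z/s)=\frac1n[z^n]\Psi(z)^n$ for $n\geq1$. As $u^m=\epsilon_mx^m$, this means
\[
[x^m]\log Y=\frac{\epsilon_mB(m)}{h\,r(m)}.
\]
The product defining the $y_i$ shows that the same coefficient is $\sum_{k\mid m}k^{-2}r(m)\epsilon_{m/k}e_{m/k}$. Hence
\[
\epsilon_mB(m)=h\sum_{k\mid m}r(m/k)^2\,\epsilon_{m/k}e_{m/k},
\]
and M\"obius inversion finishes the proof.
\end{proof}

\section{Complex quotient vs real quotient}\label{sec:compare}

We return to the setting of \S\ref{subsec:real}, and write $j:W^\circ/K\to X_\R$ for the open inclusion.

\subsection{The Euler obstruction}

\begin{prop}\label{prop:Eu}
We have $\Eu_X(0)=\chi(W^\circ/K)$, the Euler characteristic of ordinary cohomology.
\end{prop}

\begin{proof}
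For $x\in X_\R$, put $\beta(x):=\chi\big((Rj_*\Q)_x\big)$. The set $W^\circ$ is stable under positive scalars, so $\beta(0)=\chi(W^\circ/K)$. We show that $\Eu_X(x)=\beta(x)$, by induction on the codimension of the stratum $S$ through $x$. Both sides are $1$ if $S=X^\circ$.

Let $S\neq X^\circ$. Since $i_S^!Rj_*\Q=0$, the stalk $(Rj_*\Q)_x$ is $R\Gamma(L_x^\R,Rj_*\Q)$. The link is compact, so
\[
\beta(x)=\int_{L_x^\R}\beta\,d\chi.
\]
Now apply Theorem \ref{thm:reduction}(1) to the extension by zero of the constant sheaf on a stratum $S'$. We get $\chi_c(L_x\cap S')=\chi_c(L_x^\R\cap S')$. Thus \eqref{eq:BLS} becomes
\[
\Eu_X(x)=\int_{L_x^\R}\Eu_X\,d\chi.
\]
The points of $L_x^\R$ lie in strata of smaller codimension than $S$, so the two integrands agree.
\end{proof}

\begin{example}
Let $\mathbb K$ be the real numbers, the complex numbers or the quaternions. Let $K$ be the isometry group of $\mathbb K^k$, and $W=\Hom_{\mathbb K}(\mathbb K^n,\mathbb K^k)$ with $k\leq n$. Then $X$ is, respectively, the variety of symmetric $n\times n$ matrices of rank at most $k$, of all $n\times n$ matrices of rank at most $k$, or of skew $2n\times2n$ matrices of rank at most $2k$. Taking the kernel is a homotopy equivalence from $W^\circ/K$ to a Grassmannian of $\mathbb K^n$. So $\Eu_X(0)$ is the Euler characteristic of a real Grassmannian in the first case, and $\binom nk$ in the other two. These are the known values \cite{GGR, LR}.
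\end{example}

\subsection{The characteristic cycle}

\begin{prop}\label{prop:CC}
Let $w\in W$, and let $S$ be the stratum through $p(w)$. Then $c_S=1$ if $K_w$ acts on $(\fk w)^\perp$ through a finite group of orientation preserving maps. Otherwise $c_S=0$.
\end{prop}

\begin{proof}
This is clear for $S=X^\circ$. By \eqref{eq:slice}, we may assume that $w=0$, $W^K=0$ and $W\neq0$. Theorem \ref{thm:reduction}(3) gives
\[
c_S=\dim H^{\dim X}(X,X^+;\calI_X).
\]
Let $V^+:=p^{-1}(X^+)=\{a+ib\mid|a|>|b|\}$. Scaling $b$ to zero retracts the pair $(V,V^+)$ onto $(W,W\setminus0)$, equivariantly for $K$. So $H^*(V,V^+;\Q)$ is concentrated in degree $\dim_\R W=\dim V$, where it is the orientation character of $W$.

Suppose that the image of $K$ in $\GL(W)$ is infinite. Then the general $G$-orbit has positive dimension, so $\dim X<\dim V$. By the Leray spectral sequence,
\[
H^{\dim X}_{G\times\Gm}(V,V^+;\Q)=0,
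\]
where $\Gm$ acts trivially. Lemma \ref{lem:summand} gives $c_S=0$.

Suppose that the image is a finite group $\Gamma$. Then $X=V/\Gamma$ and $\calI_X=\Q_X$. Hence $H^*(X,X^+;\calI_X)=H^*(V,V^+;\Q)^\Gamma$. This is one-dimensional if $\Gamma$ preserves the orientation of $W$, and zero otherwise.
\end{proof}

\subsection{Integral coefficients}
The first two parts of the next proposition are general consequences of irreducibility, as in \cite{VW}. For perverse sheaves over $\Z$ we refer to \cite[\S3.3]{BBD} and \cite{J}.

\begin{prop}\label{prop:integral}
Let $X$ be as in \S\ref{subsec:links}, and assume that $\CC(\IC_X)$ is irreducible.
\begin{enumerate}
\item $\IC_X(\Z)\otimes^L\F_l\cong\IC_X(\F_l)$ for every prime $l$.
\item $\IC_X(\Z)$ is Verdier self-dual.
\item If $X=V\git G$ is an orthogonal quotient, then $\calI_X(\Z)|_{X_\R}\cong Rj_*\Z$. In particular, $\IH^*(X;\Z)\cong H^*(W^\circ/K;\Z)$.
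\end{enumerate}
\end{prop}

\begin{proof}
Put $P:=\IC_X(\Z)$. The kernel of multiplication by a prime $l$ on $P$ is a subobject supported off $X^\circ$, hence zero. Let $S\neq X^\circ$. By exactness, every prime acts injectively on the finitely generated group $H^{\codim S}\Mo_S(\calI_X(\Z))$. This group has rank $c_S=0$. Therefore
\begin{equation}\label{eq:vanish}
\Mo_S(\calI_X(\Z))=0\qquad\text{for }S\neq X^\circ.
\end{equation}

The complex $P\otimes^L\F_l$ is the cokernel of $l$ on $P$, so it is perverse. By \eqref{eq:vanish} and exactness, all its subquotients have zero Morse complexes along the strata $S\neq X^\circ$. A nonzero perverse sheaf has a nonzero Morse complex along any stratum which is open in its support. Hence no nonzero subquotient is supported off $X^\circ$. This proves (1).

The dual $\mathbb DP$ is the intermediate extension of $\Z_{X^\circ}[\dim X]$ for the dual perversity. There is a canonical map $P\to\mathbb DP$ which is the identity on $X^\circ$. By (1), its reduction modulo any prime is a nonzero map of simple perverse sheaves, hence an isomorphism. Its cone has finitely generated stalks and vanishes modulo every prime, so it is zero. This proves (2).

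In (3), Theorem \ref{thm:reduction}(2) and \eqref{eq:vanish} show that $F:=\calI_X(\Z)|_{X_\R}$ satisfies $i_S^!F=0$ for all $S\neq X^\circ$. Hence $F\to Rj_*j^*F=Rj_*\Z$ is an isomorphism. Since $X$ and $X_\R$ are cones, taking stalks at $0$ gives the last assertion.
\end{proof}

\section{Conclusions}

We now pass from linear quotients to moduli spaces, and obtain Theorems \ref{intro:curves} and \ref{intro:main}.

\subsection{The main theorem}

\begin{definition}\label{def:orth}
An \emph{orthogonal moduli space} is a quasi-projective variety $M$ with the following structure. It is the good moduli space of a smooth connected algebraic stack $\fM$ of finite type with affine diagonal, and at each closed point $x$ of $\fM$, the tangent space $T_x$ has a nondegenerate quadratic form invariant under the stabilizer $G_x$.
\end{definition}

We identify points of $M$ with closed points of $\fM$. By the slice theorem for stacks \cite{AHR}, the map $\fM\to M$ near $x$ is isomorphic to $[T_x/G_x]\to T_x\git G_x$ near $0$, \'etale locally on the targets. The \emph{Luna strata} of $M$ are the connected components of the loci where the pair $(G_x,T_x)$ has a given isomorphism type. In these charts they agree locally with the strata of \S\ref{subsec:real}. Let $K_x$, $W_x$ and $W_x^\circ$ be as in the introduction.

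\begin{theorem}\label{thm:main}
Let $M$ be an orthogonal moduli space, $x\in M$, and $S$ the Luna stratum through $x$.
\begin{enumerate}
\item $\Eu_M(x)=\chi(W_x^\circ/K_x)$.
\item $c_S=1$ if the image of $G_x$ in $\GL(T_x)$ is a finite subgroup of $\SL(T_x)$, and $c_S=0$ otherwise.
\item Assume that $G_y$ is connected for all $y\in M$. Then $\CC(\IC_M)$ is irreducible. The complex $\IC_M(\Z)$ is self-dual, it reduces to $\IC_M(\F_l)$ modulo every prime $l$, and
\[
H^*\big(\calI_M(\Z)_x\big)\cong H^*(W_x^\circ/K_x;\Z).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
The Euler obstruction and the Morse complexes depend only on the analytic germ. So (1) and (2) are Propositions \ref{prop:Eu} and \ref{prop:CC} at the origin of $X=T_x\git G_x$.

A connected group with finite image acts trivially, and $G_y$ acts trivially on $T_y$ only when $y$ is in the open stratum. So in (3) the characteristic cycle is irreducible, and Proposition \ref{prop:integral}(1), (2) applies to $M$. Every stratum of the cone $X$ meets every neighborhood of $0$. Hence $\CC(\IC_X)$ is irreducible too, and Proposition \ref{prop:integral}(3) gives the stalk.
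\end{proof}

\begin{remark}
Orthogonality cannot be dropped. Take the oriented triangle with each arrow doubled, and the dimension vector $(1,1,1)$. All stabilizers are connected, and the quotient is the cone over the Segre variety $(\bbP^1)^3$. A general hyperplane section of the latter is a del Pezzo surface of degree six. At the vertex, \eqref{eq:BLS} gives $\Eu=8-6=2$. The stalk of $\calI$ there is the primitive cohomology of $(\bbP^1)^3$, which has Euler characteristic $3$. By \eqref{eq:irred}, the characteristic cycle is reducible.

Smoothness of the stack is also used in an essential way. We make no claim about moduli of Higgs bundles or about Nakajima quiver varieties.
\end{remark}

\subsection{Bundles on a curve}

\begin{theorem}\label{thm:curves}
Let $C$ be a smooth connected projective curve of genus $g\geq2$.
\begin{enumerate}
\item $\CC(\IC_{M(r,d)})$ is irreducible, and $\IC_{M(r,d)}(\Z)$ is self-dual.
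\item The Euler obstruction of $M(r,d)$ at $E=\bigoplus_iE_i^{\oplus m_i}$ is given by \eqref{eq:main}.
\item For $\sG$ connected and semisimple, a Luna stratum $S$ of $M_\sG$ has $c_S=1$ if it consists of stable bundles, and $c_S=0$ otherwise.
\end{enumerate}
\end{theorem}

\begin{proof}
The stack of semistable vector bundles of rank $r$ and degree $d$ is smooth and connected, with good moduli space $M(r,d)$. At a polystable bundle $E$, the stabilizer is $\prod_i\GL_{m_i}$ and the tangent space is $\Ext^1(E,E)$. The $E_i$ are stable of the same slope. By Riemann--Roch,
\[
\dim\Ext^1(E_i,E_j)=\delta_{ij}+(g-1)r_ir_j.
\]
So $(G_E,T_E)$ is the pair $(G_m,V_m)$ for the quiver \eqref{eq:quiver} with $h=g-1$. By \S\ref{subsec:symmetric}, $M(r,d)$ is an orthogonal moduli space with connected stabilizers. Theorem \ref{thm:main}(3) gives (1).

By \eqref{eq:irred} and \eqref{eq:stalk}, the Euler obstruction at $E$ is $e_m$. As $r(m)=r$ and $\epsilon_m\epsilon_{m/k}=(-1)^{(g-1)(r-r/k)}$, Proposition \ref{prop:formula} gives (2).

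For (3), the stack of semistable $\sG$-bundles of a fixed topological type is smooth and connected, and its good moduli space is Ramanathan's projective variety $M_\sG$ \cite{Ram}. Let $P$ be a polystable bundle. Its stabilizer is the reductive group $H=\Aut(P)$, with Lie algebra $\fh=H^0(C,\ad P)$, and the tangent space is $H^1(C,\ad P)$. The bundle $P$ is stable if and only if $\fh=0$. Identify one fiber of $\ad P$ with the Lie algebra $\fg$ of $\sG$. The group $H$ acts on it through the adjoint group of $\sG$, which lies in $\SL(\fg)$.

Write $\ad P=\bigoplus_\alpha U_\alpha\otimes F_\alpha$, where the $U_\alpha$ are irreducible representations of $H$ and the $F_\alpha$ are vector bundles. Since $\ad P$ is semistable of degree zero, each $F_\alpha$ has degree zero. Applying Riemann--Roch to each $F_\alpha$, we get an isomorphism of $H$-modules
\[
H^1(C,\ad P)\cong\fh\oplus\fg^{\oplus(g-1)}.
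\]
Both $\fh$ and $\fg$ are orthogonal, so $M_\sG$ is an orthogonal moduli space.

If $\fh=0$, then $H$ is finite and acts with determinant one. Suppose $\fh\neq0$. A nonzero section of a semistable bundle of degree zero vanishes nowhere, so $\fh$ embeds in $\fg$. As $\fg$ has no center, $\fh$ acts nontrivially on $\fg$, and the image of $H$ is infinite. Theorem \ref{thm:main}(2) now gives (3).
\end{proof}

\begin{example}
At the trivial bundle, \eqref{eq:main} equals $\lfloor g/2\rfloor$ in rank two and $\binom g2$ in rank three. At a sum of $s$ pairwise non-isomorphic stable bundles, it equals $(g-1)^{s-1}r^{s-2}\prod_ir_i$.
\end{example}

\subsection{Tuples of matrices}
The real side of the comparison gives a topological meaning to the Donaldson--Thomas invariants of the quiver with one vertex and $g\geq2$ loops.

\begin{corollary}
Let $X_n$ be the affine quotient of the space of $g$-tuples of complex $n\times n$ matrices by conjugation. Let $N_n$ be the manifold of unitary conjugacy classes of $g$-tuples of Hermitian $n\times n$ matrices with no common invariant subspace other than $0$ and $\C^n$. Then
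\[
H^*(N_n;\Z)\cong\IH^*(X_n;\Z).
\]
In particular, the odd Betti numbers of $N_n$ vanish, and its even Betti numbers are the exponents $b_{n,k}$ in Theorem \ref{thm:MR}.
\end{corollary}

\begin{proof}
Let $K=\mathrm U(n)$ act on the space $W$ of Hermitian $g$-tuples. As $g\geq2$, the general tuple is irreducible. By Schur's lemma, the irreducible tuples are exactly those whose stabilizer consists of scalars. Hence $W^\circ/K=N_n$. Every stabilizer $K_w$ is a product of unitary groups, so it is connected. By Proposition \ref{prop:CC}, $\CC(\IC_{X_n})$ is irreducible. Now apply Proposition \ref{prop:integral}(3).
\end{proof}

\appendix
\section{Contractions and equivariant cohomology}\label{App}

This appendix contains the two general lemmas used above. Both are variants of known results.

\subsection{Contractions}

\begin{lemma}\label{lem:contraction}
Let $J$ be $[0,c]$ or $[0,\infty)$. Let $Y$ be a locally compact Hausdorff space, $\rho:Y\to J$ a proper map, and $Y_0:=\rho^{-1}(0)$. Assume that $Y\setminus Y_0\cong Y_1\times(J\setminus0)$ over $J\setminus0$. Let $F$ be a bounded complex on $Y$ whose cohomology sheaves are constant on each line $\{y\}\times(J\setminus0)$. Then $R\Gamma(Y,F)\to R\Gamma(Y_0,F)$ is an isomorphism.
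\end{lemma}

\begin{proof}
By \cite[Proposition 2.7.8]{KSc}, the restriction of $F$ to $Y\setminus Y_0$ is pulled back from $Y_1$. By proper base change, $R\rho_*F$ has constant cohomology sheaves on $J\setminus0$, and its stalk at $0$ is $R\Gamma(Y_0,F)$. The extension by zero to $J$ of a constant sheaf on $J\setminus0$ has no cohomology, because $J$ retracts onto $0$. So $R\Gamma(J,R\rho_*F)$ is the stalk at $0$.
\end{proof}

\subsection{From intersection cohomology to equivariant cohomology}
The following is a form of the results of \cite{Ki1, W}. It does not require the existence of stable points.

\begin{lemma}\label{lem:summand}
Let $V$ be a representation of a reductive group $G$, with quotient $p:V\to X$. Let $U\subset X$ be open in the classical topology. For every $k$, the space $H^k(X,U;\calI_X)$ is isomorphic to a direct summand of $H^k_{G\times\Gm}(V,p^{-1}U;\Q)$, where $\Gm$ acts trivially.
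\end{lemma}

\begin{proof}
Choose a faithful representation $G\subset\SL(E)$ with $E^G\neq0$, and put $n=\dim E$. Letting $\Gm$ act by scalars, we embed $G\times\Gm$ in $\GL(E)$. For large $t$, let $A:=\Hom(\C^t,E)$, and let $A^\circ\subset A$ be the set of surjections. The group $G\times\Gm$ acts freely on $A^\circ$, and $A\setminus A^\circ$ has codimension $t-n+1$.

Let $Z$ be the GIT quotient of $V\times\bbP(A)$ by $G$ with respect to $\mathcal O(1)$. It is irreducible, with a projective morphism $\pi:Z\to X$. The maximal minors are $G$-invariant sections of $\mathcal O(n)$. On the affine open set where one of them is nonzero, $G$ acts freely. Hence
\[
Z^\circ:=(V\times A^\circ)/(G\times\Gm)
\]
is a smooth open subset of $Z$, and $\pi$ is surjective. The complement of $Z^\circ$ is the image of a subset of $V\times\bbP(A\setminus A^\circ)$. Its codimension is at least $e:=t-n+1-\dim G$.

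By the decomposition theorem \cite{BBD}, $R\pi_*\calI_Z$ is a direct sum of shifts of simple perverse sheaves. Over a dense open subset of $X$, its cohomology sheaf in degree zero is a local system containing the constant sheaf. So $\calI_X$ is a direct summand of $R\pi_*\calI_Z$, and $H^k(X,U;\calI_X)$ is a direct summand of $H^k(Z,\pi^{-1}U;\calI_Z)$.

By the cosupport condition, the $!$-restriction of $\calI_Z$ to $Z\setminus Z^\circ$ lies in degrees greater than $e$. For $k<e$ we therefore have
\[
H^k(Z,\pi^{-1}U;\calI_Z)\cong H^k(Z^\circ,Z^\circ\cap\pi^{-1}U;\Q)
=H^k_{G\times\Gm}(V\times A^\circ,\,p^{-1}U\times A^\circ;\Q).
\]
The space $A^\circ$ is $2(t-n)$-connected. So for $t$ large compared with $k$, the last group is $H^k_{G\times\Gm}(V,p^{-1}U;\Q)$.
\end{proof}

\begin{thebibliography}{BDIKP}

\bibitem[AHR]{AHR} J. Alper, J. Hall, D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).

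\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BF]{BF} B. Boe, J. Fu, \emph{Characteristic cycles in Hermitian symmetric spaces}, Canad. J. Math. 49 (1997).

\bibitem[BLS]{BLS} J.-P. Brasselet, D. T. L\^e, J. Seade, \emph{Euler obstruction and indices of vector fields}, Topology 39 (2000).

\bibitem[BFL]{BFL} P. Bressler, M. Finkelberg, V. Lunts, \emph{Vanishing cycles on Grassmannians}, Duke Math. J. 61 (1990).

\bibitem[BDIKP]{BDIKP} C. Bu, B. Davison, A. Ib\'a\~nez N\'u\~nez, T. Kinjo, T. P\u adurariu, \emph{Cohomology of symmetric stacks}, arXiv:2502.04253.

\bibitem[D]{D} B. Davison, \emph{The critical CoHA of a quiver with potential}, Q. J. Math. 68 (2017).

\bibitem[E]{E} A. Efimov, \emph{Cohomological Hall algebra of a symmetric quiver}, Compos. Math. 148 (2012).

\bibitem[GGR]{GGR} T. Gaffney, N. Grulha, M. Ruas, \emph{The local Euler obstruction and topology of the stabilization of associated determinantal varieties}, Math. Z. 291 (2019).

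\bibitem[GM]{GM} M. Goresky, R. MacPherson, \emph{Stratified Morse theory}, Springer, 1988.

\bibitem[J]{J} D. Juteau, \emph{Decomposition numbers for perverse sheaves}, Ann. Inst. Fourier 59 (2009).

\bibitem[KSa]{KSa} M. Kashiwara, Y. Saito, \emph{Geometric construction of crystal bases}, Duke Math. J. 89 (1997).

\bibitem[KSc]{KSc} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[Ki1]{Ki1} F. Kirwan, \emph{Rational intersection cohomology of quotient varieties}, Invent. Math. 86 (1986).

\bibitem[Ki2]{Ki2} F. Kirwan, \emph{On the homology of compactifications of moduli spaces of vector bundles over a Riemann surface}, Proc. London Math. Soc. 53 (1986).

\bibitem[KS]{KS} M. Kontsevich, Y. Soibelman, \emph{Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson--Thomas invariants}, Commun. Number Theory Phys. 5 (2011).

\bibitem[La]{La} Y. Laszlo, \emph{Local structure of the moduli space of vector bundles over curves}, Comment. Math. Helv. 71 (1996).

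\bibitem[LP]{LP} L. Le Bruyn, C. Procesi, \emph{Semisimple representations of quivers}, Trans. Amer. Math. Soc. 317 (1990).

\bibitem[LR]{LR} A. L\H{o}rincz, C. Raicu, \emph{Local Euler obstructions for determinantal varieties}, Topology Appl. 313 (2022).

\bibitem[Lu]{Lu} D. Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973).

\bibitem[Mac]{Mac} R. MacPherson, \emph{Chern classes for singular algebraic varieties}, Ann. of Math. 100 (1974).

\bibitem[MT]{MT} Y. Matsui, K. Takeuchi, \emph{A geometric degree formula for $A$-discriminants and Euler obstructions of toric varieties}, Adv. Math. 226 (2011).

\bibitem[MR]{MR} S. Meinhardt, M. Reineke, \emph{Donaldson--Thomas invariants versus intersection cohomology of quiver moduli}, J. Reine Angew. Math. 754 (2019).

\bibitem[MoR]{MoR} S. Mozgovoy, M. Reineke, \emph{Intersection cohomology of moduli spaces of vector bundles over curves}, arXiv:1512.04076.

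\bibitem[Ra]{Ra} C. Raicu, \emph{Characters of equivariant $\mathcal D$-modules on spaces of matrices}, Compos. Math. 152 (2016).

\bibitem[Ram]{Ram} A. Ramanathan, \emph{Moduli for principal bundles over algebraic curves I, II}, Proc. Indian Acad. Sci. Math. Sci. 106 (1996).

\bibitem[Re1]{Re1} M. Reineke, \emph{Cohomology of quiver moduli, functional equations, and integrality of Donaldson--Thomas type invariants}, Compos. Math. 147 (2011).

\bibitem[Re2]{Re2} M. Reineke, \emph{Degenerate cohomological Hall algebra and quantized Donaldson--Thomas invariants for $m$-loop quivers}, Doc. Math. 17 (2012).

\bibitem[Sch]{Sch} J. Sch\"urmann, \emph{Topology of singular spaces and constructible sheaves}, Birkh\"auser, 2003.

\bibitem[S1]{S1} G. Schwarz, \emph{Lifting smooth homotopies of orbit spaces}, Publ. Math. IH\'ES 51 (1980).

\bibitem[S2]{S2} G. Schwarz, \emph{The topology of algebraic quotients}, in: Topological methods in algebraic transformation groups, Progr. Math. 80, Birkh\"auser, 1989.

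\bibitem[VW]{VW} K. Vilonen, G. Williamson, \emph{Characteristic cycles and decomposition numbers}, Math. Res. Lett. 20 (2013).

\bibitem[W]{W} J. Woolf, \emph{The decomposition theorem and the intersection cohomology of quotients in algebraic geometry}, J. Pure Appl. Algebra 182 (2003).

\bibitem[Z]{Z} X. Zhang, \emph{Chern classes and characteristic cycles of determinantal varieties}, J. Algebra 497 (2018).

\end{thebibliography}
\end{document}
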